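# List 3-colouring in polynomial time on bipartite graphs of diameter three and on graphs of diameter two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Campos, Gomes, Ibiapina, Lopes, Sau and Silva classified precolouring extension, list colouring and fall colouring on bipartite graphs of bounded diameter, except for three colours and diameter three. We solve the remaining case in polynomial time. We also give a polynomial-time algorithm for List 3-Colouring on all graphs of diameter two, which settles the complexity of 3-Colouring on these graphs. For all graphs of diameter three we obtain running time $2^{O(\sqrt n\log^{5/2}n)}$. Under the Exponential Time Hypothesis this is optimal up to the logarithmic factor in the exponent.

## 1. Introduction

In List $k$-Colouring, each vertex has a list contained in $[k]=\{1,\dots,k\}$, and we ask for a proper colouring from the lists. Precolouring extension, $k$-PreExt, is the case in which every list has size $1$ or $k$. In $k$-Fall-Colouring we ask for a proper $k$-colouring in which every closed neighbourhood contains all $k$ colours. Throughout, $n$ is the number of vertices.

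### Previous results

**Bipartite graphs.** Campos et al. [4] studied these three problems on bipartite graphs of diameter at most $d$. All three are polynomial for $d=2$. They are NP-complete when $k=3$ and $d\ge4$, and when $k\ge4$ and $d\ge3$. The case $k=d=3$ was left open. The same paper proves that retraction, surjective homomorphism and edge-surjective homomorphism to $C_6$ are NP-complete on bipartite graphs of diameter four.

**Diameter two.** Whether 3-Colouring is polynomial on graphs of diameter two is a long-standing question; see [4, 8, 11]. Mertzios and Spirakis [11] gave a $2^{O(\sqrt{n\log n})}$ algorithm. Dębski, Piecyk and Rzążewski [6] improved this to $2^{O(n^{1/3}\log^2n)}$. Polynomial algorithms are known when certain cycles are also forbidden [9, 10, 12]. Groenland, Koerts and Spirkl [8, Problem 1] ask whether quasi-polynomial time is possible.

**Diameter three.** Here 3-Colouring is NP-complete, and it has no $2^{o(\sqrt n)}$ algorithm under the Exponential Time Hypothesis [11]. The upper bound $2^{O((n\log n)^{2/3})}$ of [6] was improved in [8] to $2^{O(n^{2/3-\varepsilon})}$ for every $\varepsilon<1/33$. This is also the best published bound we know for List 3-Colouring on bipartite graphs of diameter three.

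### New results

A *2-list assignment* gives each vertex a list of at most two colours from $[3]$. A *2-list cover* of $G$ (cf. [3]) is a family of 2-list assignments such that every proper 3-colouring of $G$ respects at least one of them. Colouring from lists of size at most two reduces to 2-SAT [7]. Given a cover, we can therefore solve any List 3-Colouring instance on $G$ by intersecting its lists with each member of the cover.

**Theorem A.** For graphs of diameter at most two, a 2-list cover can be computed in polynomial time. Hence List 3-Colouring, and in particular 3-Colouring, is in P on these graphs.

**Theorem B.** For bipartite graphs of diameter at most three, a 2-list cover can be computed in polynomial time. Hence List 3-Colouring and 3-PreExt are in P on these graphs.

**Theorem C.** For graphs of diameter at most three, a 2-list cover can be computed, and List 3-Colouring can be solved, in time $2^{O(\sqrt n\log^{5/2}n)}$.

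Theorem B completes the classification of [4].

**Corollary D.** Fix $k\ge3$ and $d\ge2$. On bipartite graphs of diameter at most $d$, the problems $k$-PreExt, List $k$-Colouring and $k$-Fall-Colouring are in P if $d=2$ or $(k,d)=(3,3)$, and are NP-complete otherwise. Retraction, surjective homomorphism and edge-surjective homomorphism to $C_6$ are in P if $d\le3$, and are NP-complete otherwise.

All our algorithms are deterministic. The polynomials have very large degree, and we have not tried to optimise it.

### Method

Two differently coloured vertices force the colour of every common neighbour. We use this to make copies of a vertex that behave like the original in one family of partial colourings, but differ from each other in another family. Each round of copying multiplies the number of vertices that are provably distinct. Since there are only $n$ vertices, there can be only $O(\log n)$ rounds.

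Section 2 sets up this argument. Sections 3, 4 and 5 prove Theorems A, B and C, and are independent of each other.

Some ingredients are borrowed. Colouring one neighbourhood and finishing with 2-SAT comes from [11], and forcing common neighbours is also used in [6, 8]. Lemma 8 adapts the method of counting shattered sets that Alon, Hanneke, Holzman and Moran [1] used for partial concept classes. Lemma 9 uses random ranks as in Cohen [5]. The extremal choice in Lemma 7 is in the spirit of the spread families of [2].

## 2. Common tools

Let $G=(V,E)$ be connected, with $n\ge2$. A *colouring* is a proper 3-colouring of all of $G$. An *assignment* is any map from a subset of $V$ to $[3]$. We write $\sigma\subseteq\tau$ when $\tau$ extends $\sigma$. For distinct colours $a,b$, let $a*b$ be the third colour. Note that $a*(a*b)=b$.

### 2.1 Viable assignments and free sets

An assignment $p$ is *closed* if no edge has both ends coloured alike, and every vertex with two differently coloured neighbours is itself coloured. We use the following rule throughout.

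> If $p$ is closed, $p(u)=a\ne b=p(v)$, and $w$ is a common neighbour of $u$ and $v$, then $p(w)=a*b$.

An assignment $\sigma$ is *viable* if, for every vertex $u$, some closed extension of $\sigma$ colours $u$. A union of assignments that disagree at some vertex is regarded as not viable. Every colouring is viable, and every restriction of a viable assignment is viable.

Viability can be tested in polynomial time. To decide whether an assignment has a closed extension, repeatedly apply the rule to uncoloured vertices, and check that the result has no monochromatic edge. Do this for $\sigma\cup\{u\mapsto a\}$, for every vertex $u$ and colour $a$.

A set $Z\subseteq V$ is *free for $\sigma$* if $\sigma\cup f$ is viable for every $f:Z\to[3]$. We record three immediate facts.

- A set free for $\sigma$ avoids the domain of $\sigma$ and is free for every restriction of $\sigma$. Its subsets are also free for $\sigma$.
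- A free set is independent, since any two of its vertices may be coloured alike.
- No vertex has three neighbours in a free set, since those neighbours may be given three different colours.

### 2.2 The potential

For a family $S$ of assignments, let $\operatorname{ext}(S)$ be the set of closed assignments that extend some member of $S$. We say that $S$ *forces* colour $a$ on $v$ if $p(v)=a$ for every $p\in\operatorname{ext}(S)$. We identify a single assignment with the one-member family containing it.

For $t\in[3]$, a closed assignment $p$ *$t$-separates* $u$ and $v$ if it colours both and $\{p(u),p(v)\}=[3]\setminus\{t\}$. In that case $u\ne v$.

Fix a nonempty set $W\subseteq V$. It will be $V$ in Section 3 and one side of the bipartition in Section 4. Let $\Phi_t(S)$ be the largest size of a set $U\subseteq W$ such that every two distinct vertices of $U$ are $t$-separated by some member of $\operatorname{ext}(S)$. This member may depend on the pair. Clearly $1\le\Phi_t(S)\le n$, and
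$$\operatorname{ext}(S')\subseteq\operatorname{ext}(S)\quad\Longrightarrow\quad\Phi_t(S')\le\Phi_t(S).$$
We use $\Phi_t$ only in the analysis and never compute it.

Let $I$ be a family of assignments. A vertex $v$ is a *$(t,I)$-copy* of $u$ if there is a walk $u=u_0,u_1,\dots,u_{2k}=v$ of even length in which each $u_i$ with $i\ge1$ has a neighbour on which $I$ forces $t$.

**Lemma 1 (copying).** Suppose that $\operatorname{ext}(I)\subseteq\operatorname{ext}(S)$. Suppose also that every $u\in W$ has $g$ $(t,I)$-copies in $W$, every two of which are $t$-separated by some member of $\operatorname{ext}(S)$. Then $\Phi_t(S)\ge g\,\Phi_t(I)$.

*Proof.* Let $U$ attain $\Phi_t(I)$, and replace each vertex of $U$ by its $g$ copies. Copies of the same vertex are $t$-separated by hypothesis.

Let $u,u'\in U$ be distinct, and let $p\in\operatorname{ext}(I)$ $t$-separate them. Along a walk defining a copy of $u$, the assignment $p$ alternates between the two colours other than $t$. The walk has even length, so the copy has colour $p(u)$. Likewise every copy of $u'$ has colour $p(u')$. Thus $p$ $t$-separates each copy of $u$ from each copy of $u'$.

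We obtain $g|U|$ vertices that are pairwise $t$-separated, and hence distinct. ∎

### 2.3 Colouring one of two neighbourhoods

Suppose that $\sigma(a_1)=1$ and $\sigma(a_2)=2$ for two specified vertices $a_1,a_2$. A *$\sigma$-matching* is a family $\mathcal M$ of viable extensions of $\sigma$, together with sets $D_1\subseteq N(a_1)$ and $D_2\subseteq N(a_2)$, such that:

- every member of $\mathcal M$ colours all of $D_1\cup D_2$;
- every two distinct members differ somewhere on $D_1$ and also somewhere on $D_2$.

Members use only the colours $2,3$ on $D_1$, and only the colours $1,3$ on $D_2$.

**Lemma 2.** Suppose that every $\sigma$-matching has at most $M$ members. In time polynomial in $n$ and $M$, one can compute a family $\mathcal A$ of assignments, each with domain $N(a_1)$ or $N(a_2)$, such that every colouring extending $\sigma$ extends a member of $\mathcal A$.

*Proof.* Order each set $N(a_i)$. An *$i$-prefix* assigns colours other than $i$ to an initial segment of $N(a_i)$. It is *complete* if its domain is all of $N(a_i)$. Start with $P_1=P_2=\{\emptyset\}$, and repeat the following step as long as possible.

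> Choose incomplete $\alpha\in P_1$ and $\beta\in P_2$ such that $\sigma\cup\alpha\cup\beta$ is viable. Replace $\alpha$ in $P_1$ by its two extensions to the next vertex. Do the same with $\beta$ in $P_2$.

Each $P_i$ is the set of leaves of a growing binary tree, so a replaced prefix never returns. Consider all the steps in which $\alpha$ and $\beta$ have a given pair of lengths. Their assignments $\sigma\cup\alpha\cup\beta$ form a $\sigma$-matching. Hence there are at most $n^2M$ steps in total, and the running time is as claimed.

Let $\mathcal A$ consist of the complete prefixes in the final sets $P_1$ and $P_2$. A colouring $c\supseteq\sigma$ always extends some $\alpha\in P_1$ and some $\beta\in P_2$. The assignment $\sigma\cup\alpha\cup\beta\subseteq c$ is viable. So when the process stops, $\alpha$ or $\beta$ is complete. ∎

## 3. Graphs of diameter two

In this section $G$ has diameter at most two, and $W=V$. We show that branching on a large free set makes progress, and that Lemma 2 is efficient when there is no such set.

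**Lemma 3.** Let $Z$ be free for $\sigma$, with $|Z|=9$. Let $\sigma'$ extend $\sigma$ by giving colour $t$ to all of $Z$. Then $\Phi_t(\sigma)\ge2\Phi_t(\sigma')$.

*Proof.* Let $f:Z\to[3]$ use each colour three times. Fix $u\in V$. Since $\sigma\cup f$ is viable, it has a closed extension $p$ that colours $u$. We first prove:

> If $p$ colours $v$ and $b\ne p(v)$, then $v$ has a neighbour $w$ such that $p(w)=b$ and $w$ has a neighbour in $Z$.

Three vertices of $Z$ have colour $p(v)*b$, and $v$ has at most two neighbours in $Z$. So one of the three, say $z$, is not adjacent to $v$. Also $z\ne v$, because their colours differ. Hence $v$ and $z$ have a common neighbour $w$, and $p(w)=p(v)*(p(v)*b)=b$.

For each of the two colours $b\ne t$, choose a colour $e\notin\{p(u),b\}$. Apply the statement twice, moving from $u$ to a vertex of colour $e$ and then to a vertex $u_b$ of colour $b$. Since $\sigma'$ forces $t$ on all of $Z$, the vertex $u_b$ is a $(t,\sigma')$-copy of $u$. The two copies are $t$-separated by $p\in\operatorname{ext}(\sigma)$. Apply Lemma 1 with $g=2$. ∎

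We use the Sauer–Shelah lemma [13, 14] in the following form. Consider a family of distinct maps from a set of size at most $n$ to a fixed two-element set. If the family has more than $\sum_{i<k}\binom ni$ members, then it *shatters* some $k$-element set: all $2^k$ patterns occur on that set. In particular, more than $n^k$ members suffice.

**Lemma 4.** If no set of size $25$ is free for $\sigma$, then every $\sigma$-matching has at most $2n^{76}$ members.

*Proof.* Put $Q=n^{25}$, and suppose that a $\sigma$-matching $\mathcal M$ has more than $2nQ^3=2n^{76}$ members. Order $D_1$. Call an assignment $\alpha$ of an initial segment of $D_1$ *heavy* if more than $Q$ members of $\mathcal M$ extend it. The empty assignment is heavy. No assignment of all of $D_1$ is heavy.

Charge each member of $\mathcal M$ to the longest heavy $\alpha$ that it extends. A member charged to $\alpha$ extends one of the two extensions of $\alpha$ to the next vertex, and that extension is not heavy. So each $\alpha$ is charged at most $2Q$ times, and there are more than $nQ^2$ heavy assignments.

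The members extending a heavy $\alpha$ are pairwise different on $D_2$, so they shatter a 25-element subset of $D_2$. There are at most $Q$ such subsets and at most $n$ possible lengths of $\alpha$. Hence more than $Q$ heavy assignments have the same length and the same shattered set $\{y_1,\dots,y_{25}\}$. These heavy assignments in turn shatter a set $\{x_1,\dots,x_{25}\}\subseteq D_1$.

Consequently, every simultaneous choice of colours from $\{2,3\}$ for the $x_i$ and from $\{1,3\}$ for the $y_i$ is realised by a member of $\mathcal M$. Choosing $(2,1)$ on $(x_i,y_i)$ shows that $x_i\ne y_i$. Choosing $(3,3)$ shows that they are nonadjacent. Let $w_i$ be a common neighbour of $x_i$ and $y_i$.

The choices $(2,3)$, $(3,1)$ and $(2,1)$ force the colours $1$, $2$ and $3$ on $w_i$, respectively. So every sequence of colours for $w_1,\dots,w_{25}$ is forced by some viable extension of $\sigma$. The $w_i$ are therefore distinct and form a set free for $\sigma$, a contradiction. ∎

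**Proof of Theorem A.** Fix an edge $a_1a_2$. It suffices to cover the colourings that extend $\{a_1\mapsto1,\ a_2\mapsto2\}$, and then apply all six permutations of the colours. Build a search tree with this assignment at the root.

At a node $\sigma$, test every 25-element set for freeness. If some such set $Z$ is free, create the $3^{25}$ children $\sigma\cup f$, where $f:Z\to[3]$. Otherwise $\sigma$ is a leaf.

Every such $f$ gives some colour $t$ to at least nine vertices. By Lemma 3 and monotonicity, the product $\Phi_1\Phi_2\Phi_3$ at a child is at most half its value at the parent. This product lies in $[1,n^3]$. So the depth is at most $3\log_2n$, and the tree has $O(3^{75\log_2n})=O(n^{119})$ nodes. Every colouring that extends the root extends some leaf.

At each leaf, Lemmas 4 and 2 give a family $\mathcal A$ in polynomial time. Let $\alpha\in\mathcal A$ have domain $N(a_i)$. Give each $v\in N(a_i)$ the list $\{\alpha(v)\}$. Give every other vertex the colours that $\alpha$ does not use on its neighbours. Every vertex outside $N(a_i)$ has a neighbour in $N(a_i)$, so this is a 2-list assignment. It is respected by every colouring that extends $\alpha$. These list assignments, taken over all leaves, form the required cover. ∎

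## 4. Bipartite graphs of diameter three

Now let $G$ be bipartite, with parts $X,Y$ and diameter at most three. Any two vertices in the same part have a common neighbour. Vertices in different parts have none, so the proof of Lemma 3 does not apply. Instead we bound the size of $\sigma$-matchings directly.

Put $W=X$. Fix distinct vertices $a_1,a_2,a_3\in X$, and let $\sigma$ be the assignment $a_i\mapsto i$ for $i\in[3]$. All families in this section consist of viable extensions of $\sigma$.

### 4.1 Making many copies

Let $I$ and $O$ be nonempty families. A vertex has *type* $(a,b)$ if $I$ forces $a$ on it and $O$ forces $b$ on it. Call the pair $(I,O)$ *crossed* if $Y$ contains vertices of each of the types $(2,3)$, $(3,2)$, $(1,3)$ and $(3,1)$.

**Lemma 5.** If $(I,O)$ is crossed, then all nine types occur in $X$ and all nine occur in $Y$.

*Proof.* Suppose that types $(a,b)$ and $(a',b')$ occur in one part, where $a\ne a'$ and $b\ne b'$. Taking a common neighbour shows that the type
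$$(a,b)*(a',b'):=(a*a',\,b*b')$$
occurs in the other part.

The types $(1,1),(2,2),(3,3)$ occur in $X$, and hence in $Y$. The other six types occur in $X$ because
$$\begin{aligned}
(2,3)*(1,1)&=(3,2), & (1,3)*(2,2)&=(3,1), & (2,3)*(3,1)&=(1,2),\\
(3,2)*(1,1)&=(2,3), & (3,1)*(2,2)&=(1,3), & (3,2)*(1,3)&=(2,1).
\end{aligned}$$
Every type is a product of two types, so all nine also occur in $Y$. ∎

**Lemma 6.** Let $I,O\subseteq S$, where $(I,O)$ is crossed, and let $t\in[3]$. Suppose that $y_1,\dots,y_r\in Y$ satisfy the following conditions.

1. The family $I$ forces a colour $s_j\ne t$ on $y_j$.
2. Each $\tau\in O$ forces a colour $h_j(\tau)\ne t$ on $y_j$.
3. The functions $h_1,\dots,h_r$ on $O$ are pairwise distinct.

Then $\Phi_t(S)\ge r^{1/3}\Phi_t(I)$. Such vertices always exist for $r=2$.

*Proof.* For the last assertion, take vertices of $Y$ of the two types $(a,a)$ with $a\ne t$.

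For the inequality, fix $u\in X$. For each $\tau\in O$, choose a closed extension $p_\tau$ that colours $u$. Put $O_a=\{\tau\in O:p_\tau(u)=a\}$. A function on $O$ is determined by its restrictions to $O_1,O_2,O_3$. So there are a colour $a$ and a set $J\subseteq[r]$ of size $\lceil r^{1/3}\rceil$ such that the functions $h_j$, $j\in J$, have pairwise distinct restrictions to $O_a$.

Choose a colour $e\notin\{a,t\}$. Using Lemma 5, define the following vertices in order, for $j\in J$.

| Vertex | Chosen as a common neighbour of | Colour under $p_\tau$, for $\tau\in O_a$ |
|---|---|---|
| $u'\in Y$ | $u$ and a vertex of $X$ of type $(t,\ a*e)$ | $e$ |
| $u''\in X$ | $u'$ and a vertex of $Y$ of type $(t,\ e*t)$ | $t$ |
| $w_j\in X$ | $y_j$ and a vertex of $Y$ of type $(s_j*t,\ t)$ | $h_j(\tau)*t$ |
| $v_j\in Y$ | $u''$ and $w_j$ | $h_j(\tau)$ |
| $x_j\in X$ | $v_j$ and a vertex of $Y$ of type $(t,t)$ | $h_j(\tau)*t$ |

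The family $I$ forces $s_j*(s_j*t)=t$ on $w_j$. Hence the walk $u,u',u'',v_j,x_j$ shows that $x_j$ is a $(t,I)$-copy of $u$.

For distinct $j,j'\in J$, some $\tau\in O_a$ has $h_j(\tau)\ne h_{j'}(\tau)$. By the last row of the table, $p_\tau$ $t$-separates $x_j$ and $x_{j'}$. Apply Lemma 1 with $g=\lceil r^{1/3}\rceil$. ∎

### 4.2 Matchings are small

**Lemma 7.** Every $\sigma$-matching has at most $4n^{435}$ members.

*Proof.* Let $\mathcal M$ be a nonempty $\sigma$-matching, with sets $D_1,D_2\subseteq Y$. Classify its members by the number of vertices coloured $3$ in $D_1$ and the number coloured $3$ in $D_2$. A largest class $\mathcal M'$ has at least $|\mathcal M|/n^2$ members.

For nonempty $T\subseteq\mathcal M'$, let $V_i(T)$ be the set of vertices of $D_i$ on which the members of $T$ do not all agree. Put
$$\nu_i(T)=\max\{1,|V_i(T)|\},\qquad \Psi(T)=\nu_1(T)\,\nu_2(T)\,\Phi_1(T)\,\Phi_2(T).$$
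Each of the four factors lies in $[1,n]$ and is monotone in $T$.

Choose a nonempty $S\subseteq\mathcal M'$ that maximises $|S|/\Psi(S)^{108}$. Then $|\mathcal M'|\le n^{432}|S|$, so it suffices to prove that $|S|\le4n$. Suppose that $|S|>4n$.

For nonempty $T\subseteq S$, maximality gives $\Psi(T)/\Psi(S)\ge(|T|/|S|)^{1/108}$. Since all four factors are monotone,
$$F(T)\ge(|T|/|S|)^{1/108}\,F(S)\qquad\text{for each }F\in\{\nu_1,\nu_2,\Phi_1,\Phi_2\}.\tag{1}$$

**Step 1: choosing a scale.** For $\tau,\tau'\in S$ and $i\in\{1,2\}$, let
$$d_i(\tau,\tau')=\frac{|\{v\in D_i:\tau(v)\ne\tau'(v)\}|}{\nu_i(S)}.$$
For distinct members, both distances lie in $[1/n,1]$, by the definition of a $\sigma$-matching. A *ball of radius $\delta$* is a set $\{\tau\in S:d_i(\tau,\tau_0)\le\delta\}$, where $i\in\{1,2\}$ and $\tau_0\in S$.

Let $b_k$ be the largest size of a ball of radius $4^{-k}$. Then $b_0=|S|$. For the least $K$ with $4^K>n$, we have $b_K=1$ and $4^K\le4n<|S|$. So there is a least $k$ such that $b_{k+1}<b_k/4$.

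Put $\delta=4^{-k}$. Let $B$ be a ball of radius $\delta$ and size $b_k$, say with centre $\tau_0$ and for the distance $d_t$, where $t\in\{1,2\}$. By the choice of $k$:

- $|B|\ge\delta|S|$;
- every ball of radius $\delta/4$ has fewer than $|B|/4$ members.

Put $\rho=\delta\,\nu_t(S)$. Every member of $B$ differs from $\tau_0$ on at most $\rho$ vertices of $D_t$. Since $|B|>4b_{k+1}\ge4$, we have $\rho\ge1$.

**Step 2: a large crossed pair.** By the second property of $B$, at least $|B|^2/2$ ordered pairs $(\tau,\tau')\in B^2$ have both distances greater than $\delta/4$.

Consider such a pair. The two members use colour $3$ equally often on $D_1$. So among the vertices of $D_1$ where they differ, exactly half have the colour pair $(2,3)$ and half have $(3,2)$. Each half makes up at least a $\delta/8$ fraction of $V_1(S)$. The same holds for the colour pairs $(1,3)$ and $(3,1)$ in $V_2(S)$.

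Choose $x,x'\in V_1(S)$ and $y,y'\in V_2(S)$ uniformly and independently. Let $I_0$ consist of the members of $B$ that colour $(x,x',y,y')$ with $(2,3,1,3)$. Let $O$ consist of those that colour it with $(3,2,3,1)$. Then
$$\mathbb E\big[\,|I_0|\,|O|\,\big]\ge\frac{|B|^2}{2}\Big(\frac\delta8\Big)^4=2^{-13}\delta^4|B|^2.$$
Fix a choice for which $|I_0||O|$ is at least this large. Since $|I_0|,|O|\le|B|$ and $|B|\ge\delta|S|$,
$$|I_0|,\ |O|\ \ge\ 2^{-13}\delta^5|S|.\tag{2}$$
The vertices $x,x',y,y'$ show that $(I,O)$ is crossed for every nonempty $I\subseteq I_0$.

Define $\lambda\in(0,1)$ by $\lambda^{108}=2^{-14}\delta^5$. By (1) and (2), $\nu_t(O)\ge\lambda\,\nu_t(S)$. Equivalently,
$$\nu_t(O)/\rho\ge\lambda/\delta.\tag{3}$$

**Step 3: the vertices for Lemma 6.** We find $I\subseteq I_0$ with $|I|\ge|I_0|/2$ such that Lemma 6 applies to $(I,O)$ and $t$ with
$$r\ge\max\{2,\ \lambda/(8\delta)\}.\tag{4}$$

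If $\nu_t(O)\le16\rho$, then (3) gives $\lambda/(8\delta)\le2$. In this case take $I=I_0$ and $r=2$.

Otherwise $|V_t(O)|=\nu_t(O)>16\rho$. Put $r=\lfloor\nu_t(O)/(4\rho)\rfloor$. Then $r\ge\nu_t(O)/(8\rho)$, so (4) holds.

For $v\in D_t$, let $q(v)$ be the fraction of members of $I_0$ that differ from $\tau_0$ at $v$. Since $I_0\subseteq B$, we have $\sum_vq(v)\le\rho$. So at most $2r\rho$ vertices have $q(v)>1/(2r)$. As $|V_t(O)|\ge4r\rho$, at least $2r\rho$ vertices of $V_t(O)$ have $q(v)\le1/(2r)$.

Group the latter vertices according to the function $\tau\mapsto\tau(v)$ on $O$. The function of a group is nonconstant, so some two members of $O$ differ at every vertex of that group. Two members of $B$ differ on at most $2\rho$ vertices of $D_t$. Thus each group has at most $2\rho$ vertices, and there are at least $r$ groups.

Choose $y_1,\dots,y_r$ from different groups. Let $I$ consist of the members of $I_0$ that agree with $\tau_0$ on all these vertices. A union bound gives $|I|\ge|I_0|/2$. No member uses colour $t$ on $D_t$, so all three conditions of Lemma 6 hold.

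**Step 4: the contradiction.** By (2), $|I|\ge\lambda^{108}|S|$. Hence (1) and Lemma 6 give
$$\Phi_t(I)\ge\lambda\,\Phi_t(S)\ge\lambda\,r^{1/3}\,\Phi_t(I),$$
so $r\le\lambda^{-3}$. Together with (4), this gives $1/2\ge\lambda^3$ and $\delta\ge\lambda^4/8\ge\lambda^{13}$. Therefore
$$\lambda^{108}=2^{-14}\delta^5\ge\lambda^{42}\lambda^{65}=\lambda^{107},$$
which is impossible for $0<\lambda<1$. ∎

### 4.3 The algorithm and its consequences

**Proof of Theorem B.** We first cover the restrictions of all colourings to $X$. The colourings that omit a colour on $X$ are covered there by three constant 2-list assignments.

Every other colouring gives the colours $1,2,3$ to some triple $a_1,a_2,a_3\in X$. For each of the at most $n^3$ triples, run the algorithm of Lemma 2. By Lemma 7 this takes polynomial time. Each output $\alpha$ colours all of $N(a_1)$ or all of $N(a_2)$, and every vertex of $X$ has a neighbour in each of these two sets. So $\alpha$ excludes at least one colour at every vertex of $X$, which gives a 2-list assignment on $X$.

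Do the same with $X$ and $Y$ exchanged. Combining each list assignment on $X$ with each one on $Y$ gives a 2-list cover of $G$. ∎

**Proof of Corollary D.** The hardness statements, and the colouring problems for $d=2$, are in [4]. Let $G$ be bipartite with diameter at most three. Theorem B handles List 3-Colouring and 3-PreExt.

We claim that a colouring is a fall colouring exactly when it uses all three colours on $X$. If it does, then taking common neighbours shows that it uses all three on $Y$, and then that every vertex has neighbours of both other colours. Conversely, suppose that a fall colouring omits colour $a$ on $X$. Then every vertex of $Y$ has colour $a$, so a vertex of $X$ sees only two colours in its closed neighbourhood, a contradiction. Thus 3-Fall-Colouring reduces to $O(n^3)$ instances of 3-PreExt. A reduction of this kind also appears in [4].

Finally, $C_6$ is the categorical product $K_3\times K_2$. A homomorphism $G\to C_6$ therefore consists of a colouring and one of the two homomorphisms $G\to K_2$. So list homomorphism to $C_6$, which includes retraction, reduces to two instances of List 3-Colouring. A surjective homomorphism uses all three colours on $X$, and a fall colouring gives an edge-surjective homomorphism. Hence both surjective problems are equivalent to 3-Fall-Colouring on $G$. ∎

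## 5. General graphs of diameter three

In this section, *free* without qualification means free for the empty assignment. The first lemma needs no assumption on the diameter.

**Lemma 8.** Given an upper bound $d\ge1$ on the size of all free sets, one can compute a 2-list cover in time $2^{O(d\log^2n)}$.

*Proof.* Let $s(\sigma)$ be the number of sets that are free for $\sigma$. Then $s(\sigma)\le(n+1)^d$, and $s(\sigma)$ can be computed in time $n^{O(d)}$. If $\sigma$ is viable, then the empty set is free for it, so $s(\sigma)\ge1$.

Let $v$ be a vertex not coloured by $\sigma$, and put $\sigma_a=\sigma\cup\{v\mapsto a\}$. A set $Z$ that is free for some $\sigma_a$ avoids $v$ and is free for $\sigma$. If $Z$ is free for all three $\sigma_a$, then $Z\cup\{v\}$ is also free for $\sigma$. Therefore
$$s(\sigma_1)+s(\sigma_2)+s(\sigma_3)\le2s(\sigma).$$

Start with $\sigma=\emptyset$ and process the vertices in a fixed order. At the next vertex $v$, choose $a$ with $s(\sigma_a)\le\frac23s(\sigma)$, and create two branches.

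1. Give $v$ the list $\{a\}$ and replace $\sigma$ by $\sigma_a$. Discard this branch if $\sigma_a$ is not viable.
2. Give $v$ the list $[3]\setminus\{a\}$ and leave $\sigma$ unchanged.

Every colouring respects the lists of some surviving branch. A surviving branch takes the first option at most $k=d\log_{3/2}(n+1)$ times. So there are at most $(n+1)^k=2^{O(d\log^2n)}$ surviving branches at each depth. ∎

**Lemma 9.** If $G$ has diameter at most three, then every free set has size $O(\sqrt{n\log n})$.

*Proof.* Let $Z$ be free, with $d=|Z|\ge2$. The set $Z$ is independent, and every vertex has at most two neighbours in it. So at most $n$ pairs in $Z$ are at distance two, and all other pairs are at distance three. For each pair $z,z'$ at distance three, fix a path $z,u,v,z'$.

Let each vertex $v\in N(Z)$ independently choose a uniformly random neighbour $\ell(v)\in Z$, called its *label*. Keep the middle edge of the path $z,u,v,z'$ if $\ell(u)=z$ and $\ell(v)=z'$. This happens with probability at least $1/4$. So we may fix the labels such that the kept edges form a graph $H$ on $N(Z)$ with
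$$m\ge\frac14\left(\binom d2-n\right)\tag{5}$$
edges. The ends of each edge of $H$ have different labels, and different edges have different unordered pairs of labels. We show that $m\le4n+8n\ln n$. With (5), this proves the lemma. We may assume that $m\ge4n$.

For $A\subseteq Z$ and $v\in V(H)$, let $R_A(v)$ be the set of vertices reachable from $v$ by a path in $H$ on which every vertex other than $v$ has its label in $A$. In particular, $v\in R_A(v)$. Given a linear order on $V(H)$, put $\mu_A(v)=\min R_A(v)$. An edge $uv$ of $H$ is *$A$-live* if $\ell(u),\ell(v)\notin A$. An $A$-live edge is *tied* if $\mu_A(u)=\mu_A(v)$.

**Claim.** For every $A$ and every order, at most $n$ of the $A$-live edges are tied.

Group the tied edges by the common value of $\mu_A$ at their ends. Different groups have disjoint sets of ends. So it suffices to show that each group has no more edges than ends.

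Consider the group with value $w$, and an edge $uv$ in it. Since $u\notin R_A(v)$ and $v\notin R_A(u)$, we have $w\notin\{u,v\}$. Hence $\ell(w)\in A$. Moreover, both $u$ and $v$ have a neighbour in the component $K$ of $H[\ell^{-1}(A)]$ that contains $w$.

Consider any closed assignment that gives colour $3$ to all of $A$ and also colours $w$. It gives $w$ a colour $j\in\{1,2\}$, and it alternates between $1$ and $2$ along paths in $K$. So on $K$ it equals the map $g_j$ that takes the value $j$ at even distance from $w$ in $K$, and $3-j$ at odd distance.

Suppose that the group contains edges $u_1v_1$ and $u_2v_2$ with four distinct labels. Give colour $3$ to all of $A$. For each $j\in\{1,2\}$ and each $x\in\{u_j,v_j\}$, choose a neighbour $x'\in K$ of $x$, and give $\ell(x)$ the colour $3-g_j(x')$. This is an assignment on a subset of $Z$, so it is viable. Take a closed extension that colours $w$, say with colour $j$. Each of $u_j$ and $v_j$ then has neighbours coloured $1$ and $2$. So both have colour $3$, although they are adjacent. This is a contradiction.

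Thus the label pairs in the group pairwise intersect, so they form a triangle or a star. In the first case the group has three edges and at least three ends. In the second case, each edge has an end whose label is not the centre of the star, and these ends are distinct. This proves the claim.

Now choose the order on $V(H)$ uniformly at random. Independently, choose a uniformly random enumeration $z_1,\dots,z_d$ of $Z$, and put $A_i=\{z_1,\dots,z_i\}$. For $0\le i<d$, let $C_i$ be the number of vertices $v$ with $\mu_{A_{i+1}}(v)\ne\mu_{A_i}(v)$. We bound $\sum_i\mathbb E\,C_i$ in two ways.

For the upper bound, fix the enumeration and a vertex $v$. The sets $R_{A_i}(v)$ are nested; let $r_i$ be their sizes. The minimum changes at step $i$ with probability $1-r_i/r_{i+1}\le\ln(r_{i+1}/r_i)$. Summing over $i$ and $v$ gives
$$\sum_i\mathbb E\,C_i\le n\ln n.\tag{6}$$

For the lower bound, condition on the order and on $A_i$. Let $uv$ be an $A_i$-live edge with $\mu_{A_i}(u)<\mu_{A_i}(v)$. With probability at least $1/d$, we have $z_{i+1}=\ell(u)$. In that case $R_{A_{i+1}}(v)\supseteq R_{A_i}(u)$, so $v$ is counted by $C_i$. For a fixed $v$, different edges give disjoint events, because the neighbours of $v$ in $H$ have different labels. By the claim,
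$$\mathbb E\,C_i\ge\frac{\mathbb E[\text{number of }A_i\text{-live edges}]-n}{d}.$$
For $0\le i\le(d-1)/2$, each edge is $A_i$-live with probability
$$\frac{(d-i)(d-i-1)}{d(d-1)}\ge\frac14.$$
There are at least $d/2$ such indices $i$. With (6), this gives $n\ln n\ge\frac12(m/4-n)$, that is, $m\le4n+8n\ln n$. ∎

**Proof of Theorem C.** By Lemma 9, we may apply Lemma 8 with $d=O(\sqrt{n\log n})$. ∎

## References

1. N. Alon, S. Hanneke, R. Holzman, S. Moran. A theory of PAC learnability of partial concept classes. *FOCS 2021*.
2. R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. *Ann. of Math.* 194 (2021).
3. N. Bousquet, A. Lagoutte, S. Thomassé. Clique versus independent set. *European J. Combin.* 40 (2014). arXiv:1301.2474.
4. V. A. Campos, G. C. M. Gomes, A. Ibiapina, R. Lopes, I. Sau, A. Silva. Coloring problems on bipartite graphs of small diameter. *Electron. J. Combin.* 28(2) (2021), P2.14. arXiv:2004.11173.
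5. E. Cohen. Size-estimation framework with applications to transitive closure and reachability. *J. Comput. System Sci.* 55 (1997).
6. M. Dębski, M. Piecyk, P. Rzążewski. Faster 3-coloring of small-diameter graphs. *ESA 2021*. arXiv:2104.13860.
7. K. Edwards. The complexity of colouring problems on dense graphs. *Theoret. Comput. Sci.* 43 (1986).
8. C. Groenland, H. Koerts, S. Spirkl. Faster 3-colouring algorithm for graphs of diameter 3. *WG 2026*, LIPIcs 376, 19:1–19:13. arXiv:2601.13072.
9. T. Klimošová, V. Sahlot. 3-Coloring $C_4$ or $C_3$-free diameter two graphs. arXiv:2307.15036.
10. B. Martin, D. Paulusma, S. Smith. Colouring graphs of bounded diameter in the absence of small cycles. *Discrete Appl. Math.* 314 (2022).
11. G. B. Mertzios, P. G. Spirakis. Algorithms and almost tight results for 3-colorability of small diameter graphs. *Algorithmica* 74 (2016), 385–414.
12. Y. Murakami. List 3-coloring $C_4$-free graphs of diameter-2 in polynomial-time. arXiv:2606.30282.
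13. N. Sauer. On the density of families of sets. *J. Combin. Theory Ser. A* 13 (1972).
14. S. Shelah. A combinatorial problem; stability and order for models and theories in infinitary languages. *Pacific J. Math.* 41 (1972).
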